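\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\drop}{\operatorname{drop}}
\newcommand{\proj}{\operatorname{proj}}

\title{Uniformly finite homology and $\ell^p$-cohomology below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the uniformly finite homology of a thick Euclidean building of bounded geometry vanishes in all degrees below its dimension, as conjectured by Diana and Nowak. No group action and no assumption of large thickness is needed. The proof constructs a random contraction of the chain complex, supported on pairs $(x,y)$ for which deleting $x$ from the tuple $(o,x,y)$ lowers the length by a bounded amount. The same contraction gives a linear cofilling inequality with arbitrary coefficients, and the vanishing of $\ell^p$-cohomology below the dimension for $1\le p<\infty$. A variant shows that, for $1<p<\infty$, the $L^p$-cohomology of every semisimple group over a local field vanishes below the rank, as predicted by Gromov.
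\end{abstract}

\tableofcontents

\section{Introduction}

{\it Uniformly finite homology} $H^{\rm uf}_\ast$ is the homology of possibly infinite chains with bounded coefficients. Block--Weinberger \cite{BW} introduced it and proved that its vanishing in degree zero is equivalent to non-amenability. Few computations are known in higher degrees. Diana--Nowak \cite{DN} showed that it vanishes below degree $n$ for a product of $n$ non-amenable trees. They proved the same for {\it almost equivariant homology} $H^{\rm ae}_\ast$, whose chains take finitely many values, and conjectured that both statements hold for all thick affine buildings. Their argument uses the product structure, which an irreducible building does not have.

We prove their conjecture. A {\it Euclidean building} here is a finite product of irreducible affine buildings. It is {\it thick of bounded geometry} if the number of chambers on a panel is at least $3$ and is bounded above. We compute homology in a {\it model} (Definition \ref{model}), for example the barycentric subdivision.

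\begin{thm}[Propositions \ref{real} and \ref{integral}]\label{A}
Let $Y$ be a model of an $n$-dimensional thick Euclidean building of bounded geometry. For $0\le k<n$ and every abelian group $A$, we have
\[
H^{\rm uf}_k(Y;\R)=0,\qquad H^{\rm uf}_k(Y;\Z)=0,\qquad H^{\rm ae}_k(Y;A)=0.
\]
\end{thm}

The range is sharp, since an apartment is a bounded $n$-cycle that does not bound. The theorem includes the exotic buildings of dimension two, which may have no automorphisms.

The dual statement is an isoperimetric inequality. For a cochain $\alpha$ with values in a normed abelian group, put $\|\alpha\|_1=\sum_\sigma|\alpha(\sigma)|$.

\begin{thm}[Proposition \ref{cofill}]\label{B}
For $Y$ as above, there is a constant $C$ with the following property. If $0\le k<n$ and $\alpha$ is a finitely supported $k$-cochain with values in any normed abelian group, then there is a finitely supported $(k-1)$-cochain $\beta$ with $\|\alpha-\delta\beta\|_1\le C\|\delta\alpha\|_1$.
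\end{thm}

Inequalities of this kind are known for spherical buildings \cite{G2,LMM}. For small cochains on quotients of affine buildings of {\it large} thickness, they are due to Kaufman--Kazhdan--Lubotzky \cite{KKL} and Evra--Kaufman \cite{EK}. Theorem \ref{B} allows every thickness. It concerns the building itself, and we make no claim about its finite quotients.

Gromov \cite[Chapter 8]{G1} predicted that the $\ell^p$-cohomology of symmetric spaces and Euclidean buildings vanishes below the rank. Our method gives this as well.

\begin{thm}[Propositions \ref{lpbuilding} and \ref{lpgroup}]\label{C}
We have $\ell^pH^k(Y)=0$ for $0\le k<n$ in each of the following cases.
\begin{enumerate}
\item $Y$ is as in Theorem \ref{A}, and $1\le p<\infty$.
\item $Y$ is a model of the product of symmetric spaces and Bruhat--Tits buildings attached to a finite product $G$ of semisimple groups over local fields, $n$ is the total split rank, and $1<p<\infty$.
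\end{enumerate}
\end{thm}

The cohomology here is unreduced. In case (2) it agrees with $H^k_{\rm ct}(G,L^p(G))$; see \cite{BR}. For $p=2$, case (2) is classical \cite{BoW}. Degree one was settled by Pansu \cite{Pa} and Cornulier--Tessera \cite{CT}, and for $\widetilde A_2$-buildings by L\'ecureux--de la Salle--Witzel \cite{LSW}. L\'opez Neumann \cite{LN} treated degree two for most groups of rank at least three. Buildings of large thickness are studied in \cite{DJ,Op}. Bader--Sauer \cite{BS} report on further work in progress on Gromov's problem for algebraic groups. We have not been able to compare with that work, and it may overlap with the algebraic cases of our results.

Asao studies uniformly finite homology through the {\it length} $L(x_0,\dots,x_k)=\sum d(x_i,x_{i+1})$ of tuples \cite{As}. There the chain complex is filtered by length, and bounded chains are assembled from pieces with a fixed initial point, the bounds coming from the finiteness of the set of local types. We borrow the viewpoint of a fixed initial point, although we do not compute the pages of his spectral sequence. Fix an initial point $o$ and put
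\[
\drop(x,y)=L(o,x,y)-L(o,y).
\]
The faces of drop zero form the differential of magnitude homology, and those of bounded drop are the ones seen by finitely many pages. In a Euclidean building, only polynomially many $x$ at distance $r$ from a given $y$ have bounded drop. So it suffices to find a chain contraction that has bounded drop and whose coefficients decay exponentially. We obtain one by coning each simplex to a random chain in the building at infinity.

Several ingredients have precedents. Averaging over cones is Gromov's method \cite{G2}, developed for spherical buildings in \cite{LMM}. Young \cite{Y} coned to the building at infinity to fill cycles in horospheres. Monod \cite{Mo} used the Solomon--Tits theorem to prove vanishing below the rank in bounded cohomology. The measures on sectors are the usual harmonic measures \cite{P2}.

\paragraph{Organization of the paper.}
Section \ref{prelim} fixes conventions. Section \ref{coning} turns a chain map into the building at infinity into a contraction. Section \ref{random} constructs a random chain map with bounded drop. Section \ref{vanishing} proves the results on buildings, and Section \ref{groups} treats semisimple groups.

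\section{Preliminaries}\label{prelim}

Throughout, $X$ is a product of symmetric spaces of non-compact type and Euclidean buildings, of total rank $n\ge1$, with its CAT(0) metric $d_X$. Buildings carry their complete apartment systems, and \cite{AB} is our reference for them. The letter $C$ denotes constants that depend only on $X$ and the model.

\subsection{Models}

\begin{df}\label{model}
A {\it model} of $X$ is a uniformly contractible simplicial complex $Y$ with bounded vertex degrees, together with a quasi-isometry from its vertex set to $X$. We fix a total order on the vertices, and write $x_\sigma\in X$ for the image of the least vertex of a simplex $\sigma$.
\end{df}

Let $C_\ast(Y)$ be the complex of finite integral chains, and $C^{\rm BM}_\ast(Y)$ that of all integral chains. The groups $H^{\rm uf}_\ast$ and $H^{\rm ae}_\ast$ are computed from simplicial chains that are bounded and that take finitely many values, respectively. The group $\ell^pH^\ast$ is computed from $p$-summable real cochains. As $Y$ is uniformly contractible, $H^{\rm uf}_\ast(Y)$ agrees with the group defined by tuples in \cite{BW,As}; see \cite{DN}.

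\begin{lem}\label{fill}
For all $r,m$ there are $r',m'$ with the following property. An integral cycle of $\ell^1$-norm at most $m$, reduced if of degree $0$ and supported within distance $r$ of a vertex $v$, bounds a chain of $\ell^1$-norm at most $m'$ supported within distance $r'$ of $v$.
\end{lem}
\begin{proof}
Uniform contractibility gives $r'$. Up to isomorphism, there are only finitely many pairs consisting of a ball of radius $r'$ and such a cycle in it. This gives $m'$, as in \cite[\S2.1]{As}.
\end{proof}

\subsection{The building at infinity}

Let $\Delta$ be the spherical building at infinity of $X$. It has dimension $n-1$, and its vertices have types $1,\dots,n$, which we use to orient its simplices. Let $\widetilde C_\ast(\Delta)$ be the augmented chain complex, with the empty simplex in degree $-1$. The following is the Solomon--Tits contraction.

\begin{lem}\label{ST}
For each chamber $E$ of $\Delta$ there are homomorphisms $h_E:\widetilde C_j(\Delta)\to\widetilde C_{j+1}(\Delta)$, for $-1\le j\le n-2$, with $\del h_E+h_E\del={\rm id}$. For a simplex $\xi$, the chain $h_E(\xi)$ has $\ell^1$-norm at most $C$ and lies in every apartment containing $E$ and $\xi$. Moreover, $h_{gE}(g\xi)=gh_E(\xi)$ for every type-preserving automorphism $g$.
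\end{lem}
\begin{proof}
First let $\Delta$ be the Coxeter sphere. A simplex $\xi$ that is not a chamber lies in a wall, so some half-apartment contains both $E$ and $\xi$. The intersection $H(\xi)$ of all such half-apartments is star-shaped about the barycenter of $E$, hence contractible. Since $H(\xi)$ increases with $\xi$, induction on dimension gives a contraction $h$ with $h(\xi)$ supported in $H(\xi)$. Fix one.

In general, transport $h$ to an apartment containing $E$ and $\xi$. Any two such apartments contain $H(\xi)$, and the type-preserving isomorphism between them that fixes $E$ also fixes $H(\xi)$. So $h_E(\xi)$ is well defined and has the stated properties.
\end{proof}

\section{Coning to infinity}\label{coning}

Here we show that a chain map from $Y$ to $\Delta$ gives a contraction of $Y$ supported near finitely many flat sectors for each simplex.

Fix vectors $a_1,\dots,a_n$ spanning the edges of the model Weyl cone. Let $\xi$ be a simplex of $\Delta$, with set of types $I(\xi)$. For $x\in X$ and $\lambda\in\N^{I(\xi)}$, let $\Phi(x,\xi,\lambda)$ be the point $\sum\lambda_ia_i$ of the flat cone with apex $x$ and boundary $\xi$. The map $\lambda\mapsto\Phi(x,\xi,\lambda)$ is uniformly bi-Lipschitz. Convexity of the metric gives
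\begin{equation}\label{lip}
d_X(\Phi(x,\xi,\lambda),\Phi(x',\xi,\lambda))\le d_X(x,x').
\end{equation}

\begin{prp}\label{cone}
Let $f:\widetilde C_k(Y)\to\widetilde C_k(\Delta)$, for $-1\le k\le n-1$, be a chain map with $f(\emptyset)=\emptyset$. Then there are homomorphisms $S:C_k(Y)\to C^{\rm BM}_{k+1}(Y)$, for $0\le k\le n-1$, such that $\del S+S\del={\rm id}$ and
\begin{equation}\label{kernel}
|S(\sigma)(\eta)|\le C\sum_{\emptyset\ne\tau\subset\sigma}\ \sum_{\xi}|f(\tau)(\xi)|\cdot\#\{\lambda\in\N^{I(\xi)}\mid d_X(\Phi(x_\sigma,\xi,\lambda),x_\eta)\le C\}
\end{equation}
for all simplices $\sigma,\eta$. The coefficients of $S$ are Borel functions of $f$.
\end{prp}
\begin{proof}
Take an orthant $[0,\infty)^{I(\xi)}$ for each simplex $\xi$, and glue these along faces according to $\Delta$. Divide them into unit cubes. This gives a cube complex $\mathcal K$ with apex $0$, and $\Phi(x,\cdot)$ is defined on its vertices. Let $c(\xi)$ be the fundamental chain of the orthant of $\xi$, oriented as a product of rays. Then $\del c(\xi)=-c(\del\xi)$, where $c(\emptyset)=[0]$.

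We define a chain map $\varphi:C_\ast(Y)\otimes C_\ast(\mathcal K)\to C_\ast(Y)$ in total degrees at most $n$. Put $\varphi(\sigma\otimes[0])=\sigma$. For any other cell $e=\sigma\otimes\kappa$, choose a vertex $v_e$ of $Y$ whose image is within a fixed distance of $\Phi(x_\sigma,z)$, where $z$ is the corner of $\kappa$ nearest to the apex. By \eqref{lip}, the vertices attached to the faces of $e$ are at bounded distance from $v_e$. If $e$ has degree $0$, put $\varphi(e)=v_e$. Otherwise let $\varphi(e)$ be a filling of $\varphi(\del e)$ given by Lemma \ref{fill}. By induction on the degree, $\varphi(e)$ has bounded norm and is supported at bounded distance from $v_e$. Making every choice the first possible one in a fixed enumeration ensures measurability.

Put $g=c\circ f$ in degrees $\geq 0$. Then $\del g+g\del=-[0]\epsilon$ on $C_\ast(Y)$, where $\epsilon$ is the augmentation. For $\sigma=(v_0<\dots<v_k)$, define
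\[
S(\sigma)=-\sum_{i=0}^k(-1)^i\varphi\bigl((v_0,\dots,v_i)\otimes g(v_i,\dots,v_k)\bigr).
\]
The sum is locally finite because $\Phi$ is proper on each orthant. It equals $-\varphi(1\otimes g)\mathsf D\sigma$, where $\mathsf D$ is the Alexander--Whitney diagonal. Since $\mathsf D$ and $\varphi$ are chain maps,
\[
(\del S+S\del)\sigma=\varphi(1\otimes[0]\epsilon)\mathsf D\sigma=\varphi(\sigma\otimes[0])=\sigma.
\]
The cubes in $c(\xi)$ are indexed by their corners $\lambda\in\N^{I(\xi)}$, so \eqref{kernel} follows from the bounds on $\varphi$.
\end{proof}

\section{Length and random sectors}\label{random}

In this section and the next, $X$ is a thick Euclidean building of bounded geometry. Its irreducible factors of dimension at least two are regular \cite{P1}, and its tree factors are quasi-isometric to the $3$-regular tree. A model of $X$ is thus a model of a regular building. So we assume that each panel of type $s$ lies in $q_s+1$ chambers, where $2\le q_s\le q$.

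Let $\Ch$ be the set of chambers, $W$ the affine Weyl group with length function $\ell$, and $\delta(\cdot,\cdot)$ the Weyl distance. Let $d=\ell\circ\delta$ be the gallery distance. The number $q_w$ of chambers at Weyl distance $w$ from a given chamber is the product of the $q_s$ along a reduced word for $w$. Hence $q_w\ge2^{\ell(w)}$.

\subsection{The drop in length}

Fix $o\in\Ch$ and put $\drop(x,y)=d(o,x)+d(x,y)-d(o,y)$. This function is $2$-Lipschitz in each variable.

\begin{lem}\label{count}
For $y\in\Ch$ and integers $r,R\ge0$, the number of $x$ with $d(x,y)=r$ and $\drop(x,y)\le R$ is at most $C(1+r)^n(1+qr)^R$.
\end{lem}
\begin{proof}
There are at most $C(1+r)^n$ possible values of $\delta(y,x)$. Fix one, together with a reduced word for it, and let $y=y_0,\dots,y_r=x$ be the gallery of that type. Then
\[
\drop(x,y)=\sum_{i=1}^r\bigl(1+d(o,y_i)-d(o,y_{i-1})\bigr),
\]
and the summands are non-negative integers. If the $i$-th summand is zero, then $y_i$ is the projection of $o$ to the relevant panel of $y_{i-1}$, so it is determined by $y_{i-1}$. There are at most $R$ other steps, each with at most $q$ choices. The number of galleries is therefore at most $\sum_{j\le R}\binom rjq^j\le(1+qr)^R$.
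\end{proof}

\subsection{Harmonic measures}

Identify $W$ with the set of chambers of the Coxeter complex. Fix a special vertex $0$ of the chamber $1$, with stabilizer $W_0$ and longest element $w_0\in W_0$. We normalize the positive roots $\gamma$ so that the walls are the hyperplanes $\gamma=m$ with $m\in\Z$, and $0<\gamma<1$ on the chamber $1$. Let $Q\subset W$ be the sector on which all $\gamma$ are positive. If $v\in Q$, and all $\gamma$ are less than $1$ on $u$, then no wall separates $1$ from both $u$ and $v$. Hence
\begin{equation}\label{add}
\ell(u^{-1}v)=\ell(u)+\ell(v).
\end{equation}
This applies when $u\in w_0Q$, and when $u^{-1}$ is a translation lying in $Q$. Fix a translation $t\in W$ that moves $0$ into the interior of the sector $Q$.

An {\it isometry} is a map from a subset of $W$ to $\Ch$ that preserves Weyl distances. Every isometry extends to $W$ \cite[Theorem 5.73]{AB}. Two isometries that agree on a set also agree on its convex hull.

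\begin{lem}\label{extend}
Let $\Omega\subset\Omega'$ be non-empty finite convex subsets of $W$. All isometries on $\Omega$ have the same number of extensions to $\Omega'$.
\end{lem}
\begin{proof}
By induction we may assume that $\Omega'$ is the convex hull of $\Omega\cup\{ws\}$, where $w\in\Omega$, $ws\notin\Omega$ and $s$ is a simple reflection. By convexity, $\ell(u^{-1}ws)=\ell(u^{-1}w)+1$ for all $u\in\Omega$. So an isometry $\iota$ on $\Omega$ can send $ws$ to any of the $q_s$ chambers that are $s$-adjacent to $\iota(w)$ and different from it. Each choice extends uniquely to $\Omega'$.
\end{proof}

We call a residue of type $W_0$ a {\it block}. Blocks correspond to special vertices of the type of $0$, and all have the same size $|b|$. For a block $b$ and a chamber $E$ of $\Delta$, there is a unique isometry $\iota_E:Q\to\Ch$ whose image is the sector $Q(b,E)$ based at $b$ with boundary $E$. We call $E_b=\iota_E(1)\in b$ the {\it germ} of $E$. Every isometry on $Q$ that sends $1$ into $b$ arises in this way. For $g\in\Ch$, we put $g_b=\proj_b(g)$.

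By Lemma \ref{extend}, there is a probability measure $\nu_b$ on the chambers of $\Delta$ such that, for each finite convex set $\Omega$ with $1\in\Omega\subset Q$, the map $\iota_E|_\Omega$ is uniformly distributed among the isometries that send $1$ into $b$. For $x\in b$ we also write $\nu_x$ and $Q(x,E)$. If $y\in Q(x,E)$, then $E_b=y_b$ and $y=\iota_E(\delta(y_b,y))$. Therefore
\begin{equation}\label{diffuse}
\nu_x\{E\mid y\in Q(x,E)\}\le C\,2^{-d(x,y)}.
\end{equation}

The next lemma is known \cite{P2}. We include a short proof.

\begin{lem}\label{RN}
For each $r$ there is $M(r)$ such that $\nu_x\le M(r)\nu_{x'}$ whenever $d(x,x')\le r$.
\end{lem}
\begin{proof}
Let $b,b'$ be the blocks of $x,x'$. For $c\in\Ch$, let $U(c)$ be the set of $E$ whose germ in the block of $c$ is $c$. Suppose that $w=\delta(c_b,c)$ is a translation. We claim that $U(c)=\{E\mid\iota_E(w)=c\}$, so that $\nu_b(U(c))=(|b|q_w)^{-1}$. One inclusion is clear. For the other, let $E\in U(c)$. By \eqref{add}, sending $1$ to $c_b$, and $wQ$ to the sector of $E$ at $c$, defines an isometry. An extension to $W$ maps $Q$ to a sector based at $b$ with boundary $E$, which proves the claim.

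For each $E$, the sectors $Q(b,E)$ and $Q(b',E)$ share a subsector. So for large $j$ and $c=\iota_E(t^j)$, the element $w'=\delta(c_{b'},c)$ is also a translation. Since $d(c_b,c_{b'})\le r+2\ell(w_0)$, we have $q_{w'}\le M(r)q_{t^j}$ with $M(r)=q^{r+2\ell(w_0)}$. Hence $\nu_b(U(c))\le M(r)\nu_{b'}(U(c))$. These sets $U(c)$ are cells of a refining sequence of finite partitions that generates the topology. Every open set is a disjoint union of such cells, so the inequality holds for all Borel sets.
\end{proof}

\subsection{Opposite germs}

\begin{lem}\label{opposite}
Let $b$ be a block, and let $D,E$ be chambers of $\Delta$.
\begin{enumerate}
\item If $g\in\Ch$ and $E_b$ is opposite to $g_b$ in $b$, then for all $y\in Q(b,E)$ we have $\delta(g,y)=\delta(g,E_b)\delta(E_b,y)$ and $d(g,y)=d(g,E_b)+d(E_b,y)$.
\item If $D_b$ is opposite to $E_b$, there is a unique isometry $\iota:W\to\Ch$ with $\iota(v)=\iota_E(v)$ and $\iota(w_0v)=\iota_D(v)$ for $v\in Q$. In particular, $D$ is opposite to $E$ in $\Delta$.
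\end{enumerate}
\end{lem}
\begin{proof}
In (1) we have $\delta(E_b,g)\in w_0Q$ and $\delta(E_b,y)\in Q$, so \eqref{add} applies. For (2), apply (1) to each $g\in Q(b,D)$. This shows that the formulas define an isometry on $Q\cup w_0Q$, whose convex hull is $W$.
\end{proof}

\begin{lem}\label{tail}
Let $g$ be a chamber of $X$ or of $\Delta$. For $E$ with law $\nu_b$, let $b_j$ be the block of $\iota_E(t^j)$. The probability that $E_{b_j}$ is opposite to $g_{b_j}$ for no $j\in\{1,\dots,m\}$ is at most $(1-|b|^{-1})^m$.
\end{lem}
\begin{proof}
Any two chambers $c,c'$ of a block have a common opposite. Indeed, take $z$ opposite to $c$ and as far as possible from $c'$. If $z$ were not opposite to $c'$, then in some panel of $z$ all the other chambers would be farther from $c'$. There are at least two of them, and at most one fails to be opposite to $c$. This is a contradiction.

The product $t^m=(tw_0)w_0\cdots(tw_0)w_0$ is length-additive. Under $\nu_b$, the gallery of this type from $\iota_E(1)$ to $\iota_E(t^m)$ is uniformly random. Condition on it up to the chamber $\iota_E(t^jw_0)$, which determines $b_j$ and $g_{b_j}$. Then $E_{b_j}=\iota_E(t^j)$ is uniform among the chambers of $b_j$ opposite to $\iota_E(t^jw_0)$. So it is opposite to $g_{b_j}$ with conditional probability at least $|b|^{-1}$.
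\end{proof}

\begin{df}
A chamber $E$ of $\Delta$ is {\it $R$-outward at $x$} if $\drop(x,y)\le R$ for all $y\in Q(x,E)$.
\end{df}

\begin{lem}\label{outward}
As $R\to\infty$, the $\nu_x$-measure of the set of chambers that are $R$-outward at $x$ tends to $1$, uniformly in $x$.
\end{lem}
\begin{proof}
Apply Lemma \ref{tail} with $g=o$, and suppose that opposition occurs at some $j\le m$. By Lemma \ref{opposite}(1), we have $\drop(\iota_E(t^j),\iota_E(t^jv))=0$ for all $v\in Q$. Moreover, $d(x,\iota_E(t^j))\le\ell(w_0)+m\ell(t)$ and $d(\iota_E(v),\iota_E(t^jv))\le m\ell(t)$. So $E$ is $(2\ell(w_0)+4m\ell(t))$-outward at $x$.
\end{proof}

For opposite chambers $D,F$ of $\Delta$, let $\cA(D,F)$ be the set of the $|W_0|$ chambers in the apartment they span.

\begin{lem}\label{pairs}
For each $\varepsilon>0$ there are a constant $M$ and Borel sets $P_x$ of opposite pairs, for $x\in\Ch$, such that:
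\begin{enumerate}
\item $\nu_x\{F\mid(D,F)\notin P_x\}\le\varepsilon$ for every $D$;
\item $\iint_{P_x}\#(\cA(D,F)\cap B)\,d\nu_x(D)\,d\nu_x(F)\le M\nu_x(B)$ for every Borel set $B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P_x$ consist of the pairs that have opposite germs in some block within distance $r$ of $x$. For $r$ large, (1) follows from Lemma \ref{tail} with $g=D$. The number of these blocks is bounded. By Lemma \ref{RN}, it is therefore enough to prove the following for one block $b$: if $(D,F)$ has law $\nu_b\times\nu_b$ conditioned on opposite germs in $b$, then each of the $|W_0|$ chambers of $\cA(D,F)$ has law $\nu_b$.

Let $\iota$ be the isometry of Lemma \ref{opposite}(2) for the pair $(D,F)$, and let $\Omega_j$ be the convex hull of $w_0t^j$ and $t^j$. The restriction $\iota|_{\Omega_j}$ is determined by $\iota_D(t^j)$ and $\iota_F(t^j)$, and all admissible values of this pair have the same probability. Thus $\iota|_{\Omega_j}$ is uniform among the isometries that send $1$ into $b$. The sets $\Omega_j$ exhaust $W$. By Lemma \ref{extend}, for each $w\in W_0$, the isometry $v\mapsto\iota(wv)$ on $Q$ has the law that defines $\nu_b$. These isometries give the chambers of $\cA(D,F)$.
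\end{proof}

\subsection{A contraction with bounded drop}

Moving the quasi-isometry by a bounded amount, we attach a chamber $c_v$ to each vertex $v$ of $Y$ and send $v$ to the special vertex of the block of $c_v$. Let $c_\sigma$ be the chamber attached to the least vertex of $\sigma$. We write
\[
|\sigma|=d(o,c_\sigma),\qquad d(\sigma,\eta)=d(c_\sigma,c_\eta),\qquad \drop(\sigma,\eta)=\drop(c_\sigma,c_\eta),\qquad \nu_\sigma=\nu_{c_\sigma}.
\]
Fix $\rho$ such that $d(\sigma,\tau)\le\rho$ whenever $\tau\subset\sigma$.

\begin{prp}\label{chainmap}
There are a constant $R$, a random chain map $f$ as in Proposition \ref{cone}, and random sets $\cE(\sigma)$ of chambers of $\Delta$, such that for $0\le\dim\sigma<n$:
\begin{enumerate}
\item $\#\cE(\sigma)\le C$ and $\|f(\sigma)\|_1\le C$, and $f(\sigma)$ is supported on faces of chambers in $\cE(\sigma)$;
\item every $E\in\cE(\sigma)$ is $R$-outward at $c_\sigma$;
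\item $\mathbb E\,\#(\cE(\sigma)\cap B)\le C\nu_\sigma(B)$ for every Borel set $B$.
\end{enumerate}
\end{prp}
\begin{proof}
Put $N_0=1$ and $N_k=(k+1)|W_0|N_{k-1}$. Apply Lemma \ref{pairs} with $\varepsilon=1/(4N_{n-1})$.

We first define sets $B_k(x)$ of chambers to be avoided, by downward induction on $k$. Let $B_{n-1}(x)$ consist of the chambers that are not $R$-outward at $x$. Let $B_{k-1}(x)$ be the union of $B_k(x)$ and the set of all $D$ such that
\[
\nu_{x'}\{F\mid(D,F)\in P_{x'},\ \cA(D,F)\cap B_k(x')\ne\emptyset\}>\varepsilon
\]
for some $x'$ with $d(x,x')\le\rho$. For fixed $x'$, these $D$ have $\nu_{x'}$-measure at most $M\nu_{x'}(B_k(x'))/\varepsilon$, by Lemma \ref{pairs}(2) and Markov's inequality. With Lemma \ref{RN}, this gives
\[
\sup_x\nu_x(B_{k-1}(x))\le C\sup_x\nu_x(B_k(x)),
\]
where $C$ does not depend on $R$. By Lemma \ref{outward}, we can fix $R$ such that $\nu_x(B_0(x))\le1/2$ for all $x$.

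We now construct $f$ and $\cE$ by induction on $k=\dim\sigma$, so that $\#\cE(\sigma)\le N_k$ and $\cE(\sigma)\cap B_k(c_\sigma)=\emptyset$. The second condition implies (2). For a vertex $v$, sample $F_v$ from $\nu_v$ conditioned to lie outside $B_0(c_v)$. Put $\cE(v)=\{F_v\}$ and $f(v)=h_{F_v}(\emptyset)$.

Let $k\ge1$, and let $\mathcal D$ be the union of the sets $\cE(\tau)$ over the facets $\tau$ of $\sigma$. Call $F$ {\it admissible} if, for every $D\in\mathcal D$,
\[
(D,F)\in P_{c_\sigma}\qquad\text{and}\qquad\cA(D,F)\cap B_k(c_\sigma)=\emptyset.
\]
Each $D\in\mathcal D$ lies outside $B_{k-1}(c_\tau)$ for some facet $\tau$, so it rules out a set of $\nu_\sigma$-measure at most $2\varepsilon$. Since $\#\mathcal D\le N_{n-1}$, the admissible chambers have measure at least $1/2$. Given all choices in lower dimensions, sample $F_\sigma$ from $\nu_\sigma$ conditioned to be admissible, and put
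\[
\cE(\sigma)=\bigcup_{D\in\mathcal D}\cA(D,F_\sigma),\qquad f(\sigma)=h_{F_\sigma}f(\del\sigma).
\]
The chain $f(\del\sigma)$ is a reduced cycle of degree $k-1\le n-2$, so $\del f(\sigma)=f(\del\sigma)$. Each of its simplices is a face of some $D\in\mathcal D$, so (1) follows from Lemma \ref{ST}.

Finally, the conditional law of $F_\sigma$ is at most $2\nu_\sigma$. By induction and Lemma \ref{RN}, the expected counting measure of $\mathcal D$ is at most $C\nu_\sigma$. Now (3) follows from Lemma \ref{pairs}(2).
\end{proof}

\begin{prp}\label{contraction}
There are an integer $R$ and random homomorphisms $S:C_k(Y)\to C^{\rm BM}_{k+1}(Y)$, for $0\le k<n$, with $\del S+S\del={\rm id}$, such that:
\begin{enumerate}
\item $|S(\sigma)(\eta)|\le C$, and for fixed $\sigma$ at most $C(1+r)^n$ simplices $\eta$ with $d(\sigma,\eta)=r$ have $S(\sigma)(\eta)\ne0$;
\item $S(\sigma)(\eta)=0$ unless $\drop(\sigma,\eta)\le R$;
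\item for all $\eta$ and $r$, we have $\displaystyle\sum_{d(\sigma,\eta)=r}\mathbb E|S(\sigma)(\eta)|\le C\,2^{-r/2}$.
\end{enumerate}
\end{prp}
\begin{proof}
Apply Proposition \ref{cone} to the map $f$ of Proposition \ref{chainmap}. By \eqref{kernel} and \eqref{lip}, the coefficients of $S(\sigma)$ are bounded, and $S(\sigma)(\eta)\ne0$ only if $c_\eta$ is at bounded distance from $Q(c_\tau,E)$ for some $\tau\subset\sigma$ and $E\in\cE(\tau)$. This gives (1), and it gives (2) after increasing $R$. By Proposition \ref{chainmap}(3) and \eqref{diffuse}, we have $\mathbb E|S(\sigma)(\eta)|\le C2^{-d(\sigma,\eta)}$. By (2) and Lemma \ref{count}, the sum in (3) has at most $C(1+r)^{n+R}$ non-zero terms.
\end{proof}

\section{Vanishing for buildings}\label{vanishing}

We write $S$ for the random contraction, or for one sample of it, and put $\bar S=\mathbb ES$. Property (2) says that $S(\sigma)(\eta)\ne0$ implies
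\begin{equation}\label{height}
|\sigma|+d(\sigma,\eta)\le|\eta|+R.
\end{equation}
So each $\eta$ occurs in $S(\sigma)$ for only finitely many $\sigma$. Thus $S$ acts on arbitrary chains with any coefficients, $\bar S$ acts on arbitrary real chains, and both are contractions in degrees below $n$. In this section $\|\cdot\|$ is the supremum norm.

\subsection{Uniformly finite homology}

\begin{prp}\label{real}
We have $H^{\rm uf}_k(Y;\R)=0$ for $0\le k<n$.
\end{prp}
\begin{proof}
If $z$ is a bounded $k$-cycle, then $\del\bar Sz=z$. Proposition \ref{contraction}(3) gives $\|\bar Sz\|\le C\|z\|$.
\end{proof}

Integer coefficients need more work, since $\bar Sz$ is not integral and $Sz$ need not be bounded. We apply the two operators in turn while moving away from $o$.

\begin{prp}\label{integral}
For $0\le k<n$, we have $H^{\rm uf}_k(Y;\Z)=0$, and $H^{\rm ae}_k(Y;A)=0$ for every abelian group $A$.
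\end{prp}
\begin{proof}
Fix a sample $S$, and put $a=n+R+1$. Let $\chi_T$ denote restriction to the simplices with $|\sigma|\le T$. We use four estimates for a $k$-chain $u$. They follow from \eqref{height}, Lemma \ref{count} and Proposition \ref{contraction}.
\begin{itemize}
\item[(a)] If $u$ vanishes for $|\sigma|<s$, then $Su$ and $\bar Su$ vanish for $|\eta|<s-R$.
\item[(b)] In that case, $\|\chi_TSu\|\le C(1+T-s)^a\|u\|$ for $T\ge s$.
\item[(c)] We have $\|\bar Su\|\le C\|u\|$. If $u$ vanishes for $|\sigma|>s$, then $|\bar Su(\eta)|\le C2^{-(|\eta|-s)/2}\|u\|$.
\item[(d)] If $u$ is a cycle, then $u-\del\chi_TSu$ vanishes for $|\sigma|\le T-\rho$ and equals $u$ for $|\sigma|>T+\rho$. The same holds with $\bar S$ in place of $S$.
\end{itemize}

Let $z$ be an integral $k$-cycle with $\|z\|\le m$, where $m\ge1$. We shall choose $L>2\rho$ and $M\ge m$, and construct integral cycles $z_j$ with $z_0=z$ and
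\[
z_j=0\ \text{ for }|\sigma|<jL-\rho,\qquad z_j=z\ \text{ for }|\sigma|>jL+\rho,\qquad\|z_j\|\le M.
\]
The constants below do not depend on $j$, $L$, $M$ or $m$.

Given $z_j$, put $T=(j+1)L$ and $w=\chi_T\bar Sz_j$. Round each coefficient of $w$ to a nearest integer to obtain $v$, and put $u=z_j-\del v$. By (d), the cycle $z_j-\del w$ vanishes for $|\sigma|\le T-\rho$ and equals $z$ for $|\sigma|>T+\rho$. In the remaining band, write $\bar Sz_j=\bar Sz+\bar S(z_j-z)$ and apply (c) with $s=jL+\rho$. Since $\|\del(w-v)\|\le C$, we obtain
\[
\|u\|\le C(m+2^{-L/2}M).
\]
Moreover, $u$ vanishes for $|\sigma|<jL-2\rho-R$ by (a), and $u=z$ for $|\sigma|>T+\rho$.

Next put $v'=\chi_TSu$ and $z_{j+1}=u-\del v'$. By (d), $z_{j+1}$ has the required support properties. By (b),
\[
\|z_{j+1}\|\le C_1L^a(m+2^{-L/2}M)
\]
for a constant $C_1\ge1$. Choose $L$ with $C_1L^a2^{-L/2}\le1/2$, and put $M=2C_1L^am$. Then $\|z_{j+1}\|\le M$, and the induction continues.

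The integral chains $y_j=v+v'$ satisfy $\del y_j=z_j-z_{j+1}$ and are bounded uniformly in $j$. They are supported where $jL-2\rho-2R\le|\eta|\le(j+1)L$, so their supports have bounded overlap. Since $z_j\to0$ pointwise, $\sum_jy_j$ is a bounded integral chain with boundary $z$.

Finally, a cycle that takes finitely many values in $A$ has coefficients in a subgroup isomorphic to $\Z^i\oplus A_0$, with $A_0$ finite. We fill its $\Z$-components as above, and its $A_0$-component by $S$. The resulting chain takes finitely many values.
\end{proof}

\begin{rem}
For a graph of bounded geometry that is quasi-isometric to $X$, the spectral sequence of \cite{As} therefore has $E^{{\rm uf},\infty}=0$ in total degrees below $n$. If the graph is diagonal, its uniformly finite path homology vanishes in these degrees by \cite[Theorem 1.4]{As}. This applies to the $1$-skeleton of a thick locally finite $\widetilde A_n$-building with $n\ge2$, which is weakly modular \cite{HH} and hence diagonal \cite{MNST}.
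\end{rem}

\subsection{Cofilling and $\ell^p$-cohomology}

For a cochain $\alpha$, write $\alpha S$ for the cochain $\sigma\mapsto\alpha(S\sigma)$. If $\alpha$ is finitely supported of degree $k<n$, then
\begin{equation}\label{dual}
\alpha=\delta(\alpha S)+(\delta\alpha)S,
\end{equation}
where the first term is absent when $k=0$.

\begin{prp}\label{cofill}
Theorem \ref{B} holds.
\end{prp}
\begin{proof}
The cochain $\beta=\alpha S$ is finitely supported by \eqref{height}. By \eqref{dual} and Proposition \ref{contraction}(3),
\[
\mathbb E\|\alpha-\delta\beta\|_1\le\sum_\eta|\delta\alpha(\eta)|\sum_\sigma\mathbb E|S(\sigma)(\eta)|\le C\|\delta\alpha\|_1.
\]
So some sample satisfies the required inequality.
\end{proof}

\begin{prp}\label{lpbuilding}
We have $\ell^pH^k(Y)=0$ for $0\le k<n$ and $1\le p<\infty$.
\end{prp}
\begin{proof}
Let $\bar S_r$ be the part of $\bar S$ with $d(\sigma,\eta)=r$. By Proposition \ref{contraction}, the map $\alpha\mapsto\alpha\bar S_r$ has norm at most $C(1+r)^n$ on $\ell^\infty$, and at most $C2^{-r/2}$ on $\ell^1$. By interpolation, its norm on $\ell^p$ is at most $C(1+r)^n2^{-r/(2p)}$, which is summable in $r$. Hence $\alpha\mapsto\alpha\bar S$ is bounded on $\ell^p$. The expectation of \eqref{dual} extends by density to all $\alpha\in\ell^p$. For a cocycle it gives $\alpha=\delta(\alpha\bar S)$.
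\end{proof}

\section{Semisimple groups}\label{groups}

When $p>1$ and there is a transitive group of symmetries at infinity, the bound on the drop can be replaced by the decay of spherical averages. The argument then covers symmetric spaces too.

Let $G$ be a finite product of groups of rational points of connected semisimple groups over local fields, and let $X$ be the associated space. Choose $x_0\in X$ special in each building factor, with stabilizer $K$. We may assume that every $x_\sigma$ lies in $Gx_0=G/K$.

By the Iwasawa decomposition, the stabilizer $K_x$ of $x\in G/K$ is transitive on the chambers of $\Delta$. Let $\nu_x$ be its invariant probability measure on them. The Radon--Nikodym derivatives are continuous, so $\nu_x\le M(r)\nu_{x'}$ for $d_X(x,x')\le r$.

Choose the vectors $a_i$ of Section \ref{coning} to be translation vectors of elements of a maximal split torus. For $\lambda\in\N^n$, let $a^\lambda$ be the corresponding product of these elements, and define
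\[
M_\lambda u(x)=\int u(\Phi(x,E,\lambda))\,d\nu_x(E),\qquad x\in G/K.
\]
This is convolution with the bi-$K$-invariant probability measure on $Ka^\lambda K$. Matrix coefficients of $K$-invariant unit vectors in $L^2(G)$ are bounded by the Harish-Chandra function $\Xi$, and $\Xi(a^\lambda)\le Ce^{-c|\lambda|}$ for some $c>0$; see \cite{CHH}. So $M_\lambda$ has norm at most $Ce^{-c|\lambda|}$ on $L^2(G/K)$. It has norm at most $1$ on $L^1$ and $L^\infty$. Interpolation gives
\begin{equation}\label{KS}
\sum_{\lambda\in\N^n}\|M_\lambda\|_{L^p\to L^p}<\infty\qquad(1<p<\infty).
\end{equation}

\begin{prp}\label{lpgroup}
For a model $Y$ of $X$, we have $\ell^pH^k(Y)=0$ for $0\le k<n$ and $1<p<\infty$.
\end{prp}
\begin{proof}
For each simplex $\sigma$ of dimension less than $n$, choose independently a chamber $F_\sigma$ with law $\nu_{x_\sigma}$. Define a chain map by $f(\emptyset)=\emptyset$ and $f(\sigma)=h_{F_\sigma}f(\del\sigma)$. By Lemma \ref{ST}, the chain $f(\tau)$ has bounded norm and is a $G$-equivariant function of the family $(F_{\tau'})_{\tau'\subset\tau}$.

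Let $\tau\subset\sigma$ and $x=x_\sigma$. The law of this family is at most a constant times a power of $\nu_x$, which is $K_x$-invariant. Hence the measure
\[
B\longmapsto\mathbb E\sum_{\xi\in B}|f(\tau)(\xi)|
\]
is dominated by a $K_x$-invariant measure of bounded mass. Since $K_x$ is transitive on the simplices of each type, this measure is at most $C$ times the image of $\nu_x$ on each type.

Let $S$ be given by Proposition \ref{cone}, and put $\bar S=\mathbb ES$. For a cochain $\alpha\in\ell^p$ of degree at most $n$, define a function on $G/K$ by
\[
u_r(z)=\sum_{d_X(z,x_\eta)\le r}|\alpha(\eta)|.
\]
Bounded geometry gives $\|u_r\|_{L^p}\le C_r\|\alpha\|_p$. By \eqref{kernel} and the previous paragraph, there is a fixed $r$ such that
\[
|\alpha\bar S(\sigma)|\le C\sum_{\lambda\in\N^n}M_\lambda u_r(x_\sigma).
\]
If $z\in G/K$ and $d_X(z,x_\sigma)\le1$, then $M_\lambda u_r(x_\sigma)\le CM_\lambda u_{r+1}(z)$, by \eqref{lip} and $\nu_{x_\sigma}\le M(1)\nu_z$. The unit balls of $G/K$ about the points $x_\sigma$ have equal positive measure and bounded overlap. So \eqref{KS} gives
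\[
\|\alpha\bar S\|_p\le C\sum_\lambda\|M_\lambda u_{r+1}\|_{L^p}\le C(p)\|\alpha\|_p.
\]
The identity \eqref{dual} holds pointwise for finitely supported $\alpha$. Its expectation extends to $\ell^p$ by density, so every $\ell^p$-cocycle $\alpha$ of degree $k<n$ equals $\delta(\alpha\bar S)$.
\end{proof}

\end{document}
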